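\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\db{\bar\partial}
\def\Op{\operatorname{Op}}
\def\supp{\operatorname{supp}}
\def\dv{\operatorname{div}}
\def\Lv{\mathcal L}
\def\Po{\mathcal P}
\def\D{\mathcal D}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\begin{document}
\title[Loss of derivatives for the Kohn Laplacian]{Loss of derivatives for the Kohn Laplacian and the $\db$-Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kohn found sums of squares of complex vector fields which are hypoelliptic and yet lose derivatives. We show that this happens for $\Box_b$ and for the $\db$-Neumann problem themselves, already on a bounded domain in $\C^3$ with real analytic boundary.

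The examples are instances of a general criterion. On a real analytic CR manifold satisfying Kohn's condition of holomorphic dimension zero, $\Box_b$ is hypoelliptic on functions if and only if the Levi form is nowhere definite. Under the same condition, the $\db$-Neumann problem for $(0,n)$-forms in $\C^{n+1}$ is hypoelliptic if and only if the Levi form is nowhere negative definite. The loss is bounded in terms of the dimension alone. For tubes it is at most $\frac{n-1}2$, and this bound is optimal.
\end{abstract}
\maketitle

\section{Introduction and statement of theorems}

J. J. Kohn proved in \cite{K2005} that the operator
$$P_k=L\bar L+\bar L|z|^{2k}L,\qquad L=\frac{\partial}{\partial z}+i\bar z\frac{\partial}{\partial t},$$
is hypoelliptic although it loses $k-1$ derivatives. We say that $P$ loses at most $\lambda$ derivatives if, on every open set, $Pu\in H^s_{loc}$ implies $u\in H^{s-\lambda}_{loc}$.

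Bove, Derridj, Kohn and Tartakoff \cite{BDKT} extended this to rigid hypersurfaces of type $2m$, with the loss $\frac{k-1}m$. They proved two estimates, one for functions of small support and one with cut-off functions, and asked how the two are related. For general complex vector fields the first does not give the second: Christ \cite{Ch} destroyed the hypoellipticity of $P_k$ by adding one variable. See \cite{PP,BMT} for further examples.

The fields $\bar L,\bar z^kL$ do not define a CR structure. One would like to know whether the phenomenon occurs for the operators from which the subject grew, $\Box_b$ and the $\db$-Neumann Laplacian $\Box$. On bounded pseudoconvex domains with real analytic boundary the $\db$-Neumann problem is subelliptic \cite{K1979,DF}, so we must leave the pseudoconvex case. There the regularity of $\Box_b$ on functions was studied in \cite{HN2000,AHNP}, and that of $\Box$ in \cite{Ho,HR}. These papers assume, in essence, that a smooth partial trace of the Levi form has a sign, and their estimates have no loss. We shall assume only that one eigenvalue has a sign.

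The closest earlier work is that of Journ\'e and Tr\'epreau \cite{JT}. They found polynomial systems of $n$ commuting vector fields in $n+1$ variables which are hypoelliptic by Maire's theorem \cite{Ma} but lose derivatives in $L^2$. Those systems are not CR structures, and the result concerns the system and not its Laplacian. The distinction matters; see Remark \ref{product}.

Let $M$ be a real analytic CR manifold of real dimension $d$, CR dimension $n$ and any codimension. In a coordinate patch, $T^{0,1}M$ has a basis of commuting analytic fields $Z_1,\dots,Z_n$. Put $Zu=(Z_1u,\dots,Z_nu)$ and $\ell_j(x,\xi)=\langle Z_j,\xi\rangle$, and let $H_j$ be the Hamilton field of $\ell_j$. For $c\in\C^n$ write $Z_c=\sum c_jZ_j$ and $H_c=\sum c_jH_j$. The characteristic set and the Levi form are
$$\Sigma=\{\ell_1=\dots=\ell_n=0\}\subset T^*M\setminus0,\qquad
\Lv_{(x,\xi)}(c)=-i\langle[Z_c,\bar Z_c],\xi\rangle .$$
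Let $\Sigma_\geq$ be the part of $\Sigma$ where $\Lv\geq0$. We use two conditions at a point $\rho_0\in T^*M\setminus0$.

\begin{itemize}
\item[(W)] $\Lv_\rho$ is not positive definite for any $\rho\in\Sigma$ near $\rho_0$.
\item[(K)] Near $\rho_0$, $\Sigma_\geq$ contains no real analytic submanifold $Y$ such that at each point of $Y$ some $H_c$, $c\neq0$, lies in $\C\otimes TY$.
\end{itemize}

On $\Sigma$, the field $H_c$ is tangent to $\Sigma$ exactly when $c$ is a null vector of $\Lv$, and it projects to $Z_c$. So (K) is the microlocal form of Kohn's condition \cite{K1979} that there be no submanifold of positive holomorphic dimension. For pseudoconvex hypersurfaces that condition means that there are no complex curves \cite{DF}. Clearly (K) holds if the Levi degenerate points of $\Sigma_\geq$ lie over a totally real submanifold.

We treat all operators
\begin{equation}\label{P}
P=\sum Z_j^*A_{jk}Z_k,
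\end{equation}
where $A$ is a formally self-adjoint, properly supported, classical pseudodifferential matrix of order $a$ whose principal symbol is positive definite at $\rho_0$. For any smooth metric and density, $\Box_b$ on functions is a positive function times such an operator, with $a=0$.

We work one frequency $1/h$ at a time. We write $\|\cdot\|$ for the $L^2$ norm and $\Op(b)=b(x,hD)$. The relation $b\prec b'$ means that $b'=1$ near $\supp b$, and $\lesssim$ hides a constant independent of $h$. For $\kappa\geq0$ we say that $(E_\kappa)$ holds at $\rho_0$ if there is a neighborhood $U$ of $\rho_0$ such that, for each $b\in C_0^\infty(U)$,
\begin{equation}\tag{$E_\kappa$}
\|v\|\lesssim h^{-\kappa}\|Zv\|+O(h^\infty)\|w\|,\qquad v=\Op(b)w,\quad w\in L^2 .
\end{equation}
This is the small support estimate $\|v\|_{-\kappa}\lesssim\|Zv\|$ in microlocal form. By a \emph{tube} we mean a hypersurface in $\C^{n+1}$ which is locally $\Re z_0=F(\Re z_1,\dots,\Re z_n)$ in some holomorphic coordinates, with $F$ real analytic.

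\begin{proposition}\label{p1}
Condition {\rm(W)} implies $(E_\kappa)$ with $\kappa=1+\frac d2$. For a tube it implies $(E_\kappa)$ with $\kappa=\frac{n-1}4$.
\end{proposition}

The next result says that, for CR structures satisfying (K), the small support estimate does imply the localized one, with the expected loss.

\begin{proposition}\label{p2}
Assume {\rm(K)} and $(E_\kappa)$ at $\rho_0$. If $b_0\prec b_1$ are supported near $\rho_0$, then for each $u\in\mathcal E'$,
$$\|\Op(b_0)u\|\lesssim h^{a-2\kappa}\|\Op(b_1)Pu\|+O(h^\infty).$$
Hence $Pu\in H^s$ at $\rho_0$ implies $u\in H^{s+a-2\kappa}$ at $\rho_0$, and $\rho_0\notin WF(Pu)$ implies $\rho_0\notin WF(u)$.
\end{proposition}

For $n\geq2$, $m\geq2$ even, an integer $k>m$ and $x\in\R^n$, set
\begin{equation}\label{phi}
\phi_0=\sum_{j=2}^n\big(\Re(x_1+ix_j)^m\big)^2,\qquad\phi=\phi_0-|x|^{2k},
\end{equation}
$$\lambda_{m,k}=\frac{n-1}2\Big(1-\frac mk\Big)+\frac{n-2}{2k}-\frac n{2m}.$$
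Note that $\lambda_{m,k}$ approaches $\frac{n-1}2$ when $k\gg m\gg1$.

\begin{proposition}\label{p3}
On the tube with $F=\sqrt{1+\phi}$, {\rm(W)} and {\rm(K)} hold at all covectors over a neighborhood of the point $(1,0,\dots,0)$. Let $\rho_0=-d\Im z_0$ at this point. For every $P$ as in \eqref{P} and every $s$, there is $u$, with arbitrarily small support and with $WF(u)$ in an arbitrarily small cone about $\rho_0$, such that $Pu\in H^s$ and $u\notin H^t$ for all $t>s+a-\lambda_{m,k}$.
\end{proposition}

\begin{theorem}\label{t1}
Let $M$ be a real analytic CR manifold satisfying {\rm(K)} everywhere. Then $\Box_b$ is hypoelliptic on functions if and only if the Levi form is definite at no point of $\Sigma$. In that case it loses at most $d+2$ derivatives, and at most $\frac{n-1}2$ if $M$ is a tube.
\end{theorem}

Now let $\Omega=\{r<0\}\subset\C^{n+1}$ be a bounded domain with smooth boundary $M$. Let $\Sigma^-$ consist of the positive multiples of the real form $i\partial r|_M$. On $\Sigma^-$, $\Lv$ is a negative multiple of the Levi form of $\Omega$. We call $\Box$ hypoelliptic at a boundary point if every $u\in\operatorname{Dom}\Box$ is smooth up to the boundary near that point whenever $\Box u$ is.

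\begin{theorem}\label{t2}
Let $V\subset M$ be open and real analytic, and assume {\rm(K)} on $\Sigma^-$ over $V$. Then $\Box$ is hypoelliptic on $(0,n)$-forms at all points of $V$ if and only if the Levi form of $\Omega$ is nowhere negative definite on $V$. In that case it loses at most $2n+3$ derivatives there, and at most $\frac{n-1}2$ if $V$ is a tube.
\end{theorem}

\begin{theorem}\label{t3}
Let $n\geq2$ and $0<\lambda<\frac{n-1}2$. There is a bounded Reinhardt domain $\Omega\subset\C^{n+1}$, whose boundary is a real analytic tube, with the following properties.
\begin{enumerate}
\item $\Box$ is hypoelliptic on $(0,n)$-forms at every boundary point. For each $s\geq\frac{n+3}2$ there is $u\in\operatorname{Dom}\Box$ with $\Box u\in H^s(\Omega)$ and $u\notin H^{s-\lambda}(\Omega)$.
\item $\Box_b$ is hypoelliptic on functions in an open set $V\subset\partial\Omega$. For each $s$ there is $u\in\mathcal E'(V)$ with $\Box_bu\in H^s$ and $u\notin H^{s-\lambda}$.
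\end{enumerate}
\end{theorem}

We do not treat the intermediate form degrees, and we do not claim that the bound $d+2$ is sharp.

Several ideas come from earlier work. The general case of Proposition \ref{p1} is a quantitative form of the maximum principle of Hill and Nacinovich \cite{HN2003}; see also \cite{NP}. The tube case is an $L^2$ form of Maire's integration along descending curves \cite{Ma}. The mechanism of the loss in Proposition \ref{p3}, and the exponent $\frac{n-1}4$, go back to \cite{JT}. What is needed in addition is an example whose Hessian is nowhere definite. Proposition \ref{p2} combines Kohn's multiplier ideals \cite{K1979} with corrected cut-offs in the manner of Tartakoff \cite{Ta,BDKT}.

\section{Preliminary observations and lemmas}

We use the semiclassical calculus of \cite[Chapter 4]{Zw}. For $0\le\delta<\frac12$, $S_\delta$ is the class of symbols supported in a fixed compact set with $\partial^\alpha b=O(h^{-\delta|\alpha|})$. The parameter $h$ may run over any set accumulating at $0$. All families $u=u_h$ are tempered, that is, $\|u\|_{H^{-N}}=O(h^{-N})$ for some $N$.

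Let $e_\rho$ be the normalized Gaussian coherent state at $\rho$. We call $u$ \emph{negligible} on a set $E=E_h$ if $\sup_{\rho\in E}|(u,e_\rho)|=O(h^\infty)$. It suffices to check this at each family of points $\rho_h\in E_h$. The formula $u=(2\pi h)^{-d}\int(u,e_\rho)e_\rho\,d\rho$ gives two standard facts, in which $b\in h^{-N}S_\delta$ and $\delta'<\frac12$.
\begin{itemize}
\item If $u$ is negligible within distance $h^{\delta'}$ of $\supp b$, then $\Op(b)u=O(h^\infty)$.
\item If $\Op(b)u=O(h^\infty)$ and $b=1$ within distance $h^{\delta'}$ of $\rho_h$, then $u$ is negligible at $\rho_h$.
\end{itemize}

Choose a self-adjoint semiclassical operator $A_h$ of order zero, with $A_h\geq c>0$, which equals $h^aA$ microlocally near $\rho_0$. Put $P_h=Z^*A_hZ$. In the rest of this section $u$ is a family such that $P_hu$ is negligible near $\rho_0$, the points $\rho_h$ are near $\rho_0$, and we omit terms which are $O(h^\infty)$.

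A \emph{cut-off at $(\rho_h,\delta)$} is a symbol $\chi_0((\rho-\rho_h)/h^\delta)$, with $\chi_0$ real, smooth and compactly supported in the unit ball. We use the same letter for a cut-off and its operator.

\begin{lemma}\label{iter}
Let $0<\delta<\frac14$, $\gamma>0$ and $\kappa\in\R$. Suppose that for all cut-offs $\psi\prec\tilde\chi$ at $(\rho_h,\delta)$ there is an operator $\Psi$, with symbol in some $h^{-N}S_\delta$ and supported in $\supp\psi$, such that
\begin{itemize}
\item[(a)] $\|\Psi u\|\lesssim h^{-\kappa}\|Z\Psi u\|$;
\item[(b)] $\|(\Psi-\psi)w\|\lesssim h^\gamma\|\tilde\chi w\|$ for $w=u,Z_1u,\dots,Z_nu$;
\item[(c)] $\|[Z,\Psi]u\|\lesssim h^{\kappa+\gamma}\|\tilde\chi u\|$.
\end{itemize}
Then $u$ is negligible at $\rho_h$.
\end{lemma}

\begin{proof}
We may assume $\gamma\le\frac12\le1-2\delta$. Let $\chi\prec\tilde\chi$. With $\psi=\chi$ the three hypotheses give
$$\|\chi u\|\lesssim h^{-\kappa}\|\tilde\chi Zu\|+h^\gamma\|\tilde\chi u\|.$$
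Next take $\psi$ to be the cut-off with symbol $\chi^2$. Then
$$0=(P_hu,\Psi u)=(A_hZu,\Psi Zu)+(A_hZu,[Z,\Psi]u).$$
By (b) and the calculus, the first term on the right is $(A_h\chi Zu,\chi Zu)+O(h^\gamma)\|\tilde\chi Zu\|^2$. Using (c) for the second,
$$\|\chi Zu\|^2\lesssim h^\gamma\|\tilde\chi Zu\|^2+h^{\kappa+\gamma}\|\tilde\chi Zu\|\,\|\tilde\chi u\|.$$
So $\mathcal N(\chi)=\|\chi Zu\|+h^{\kappa+\gamma/2}\|\chi u\|$ satisfies $\mathcal N(\chi)\lesssim h^{\gamma/4}\mathcal N(\tilde\chi)$. Iterating along nested cut-offs gives $\mathcal N(\chi)=O(h^\infty)$.
\end{proof}

\begin{definition}
A continuous germ $g$ at $\rho_0$ is a \emph{multiplier} for $u$ if, for some $\epsilon>0$ and some neighborhood $U$ of $\rho_0$, $u$ is negligible on $U\cap\{|g|\geq h^\epsilon\}$.
\end{definition}

If the $g_i$ are finitely many multipliers and $|g|^N\le C\sum|g_i|$, then $g$ is a multiplier. Our aim will be to show that $1$ is a multiplier.

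\begin{lemma}\label{first}
Let $\lambda_1$ be the least eigenvalue of $\Lv$. The function
$$\mu=\sum|\ell_j|+\max(0,-\lambda_1),$$
whose zero set is $\Sigma_\geq$, is a multiplier.
\end{lemma}

\begin{proof}
Let $\mu(\rho_h)\geq h^{1/10}$, let $\psi$ be a cut-off at $(\rho_h,\frac15)$, and put $v=\psi u$. For a smooth symbol $f$ we have $\Op(f)v=f(\rho_h)v+O(h^{1/5})\|v\|$. After splitting the set of $h$ there are two cases.

If $|\ell_j(\rho_h)|\gtrsim h^{1/10}$ for some $j$, then $\|Zv\|\gtrsim h^{-9/10}\|v\|$. Otherwise $-\Lv_{\rho_h}(c)\gtrsim h^{1/10}$ for a unit vector $c=c_h$, and
$$\|Z_cv\|^2\geq([Z_c^*,Z_c]v,v)\geq-h^{-1}\Re(\Op(\Lv(c))v,v)-C\|v\|^2\gtrsim h^{-9/10}\|v\|^2.$$
Since $[Z,\psi]=O(h^{-1/5})$, Lemma \ref{iter} applies with $\Psi=\psi$, $\kappa=-\frac9{20}$ and $\gamma=\frac14$.
\end{proof}

\section{Proof of Proposition \ref{p1}. The general case}

Off $\Sigma$ the system is elliptic, so let $\rho_0=(0,\xi_0)\in\Sigma$. Let $b$ be supported in the ball of small radius $\epsilon$ about $\rho_0$, and let $v=\Op(b)w$ with $\|w\|=1$. Then $v$ is supported in $|x|<\epsilon$, and Bernstein's inequalities give
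\begin{equation}\label{bern}
\begin{split}
\|(hD-\xi_0)v\|_\infty&\le C\epsilon\|v\|_\infty+O(h^\infty),\\
\|\partial^\alpha Zv\|_\infty&\lesssim h^{-|\alpha|-d/2}\|Zv\|+O(h^\infty).
\end{split}
\end{equation}
Here and below $C$ does not depend on $\epsilon$. We may assume that the first error term is less than $\epsilon\|v\|_\infty$, since otherwise there is nothing to prove.

Let $x_1$ be a maximum point of $|v|e^{|x|^2}$, so that $\|v\|_\infty\le2|v(x_1)|$. We claim that, for small $\epsilon$, it is impossible to have
\begin{equation}\label{small}
|Z_jv(x_1)|\le\epsilon|v(x_1)|,\quad|\bar Z_iZ_jv(x_1)|\le\epsilon|v(x_1)|\quad\text{for all }i,j.
\end{equation}
Given the claim, \eqref{bern} yields $\|v\|\lesssim\|v\|_\infty\lesssim h^{-1-d/2}\|Zv\|+O(h^\infty)$, as required.

Suppose that \eqref{small} holds. Write $v=e^{R+i\Theta}$ near $x_1$ and put $\xi=d\Theta(x_1)$. Then $dR(x_1)=O(\epsilon)$, and $|h\xi-\xi_0|\le C\epsilon$ by \eqref{bern}. From $Z_jv/v=Z_jR+iZ_j\Theta$ we get $\ell_j(x_1,\xi)=O(\epsilon)$.

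The fields $\Re Z_j,\Im Z_j$ are independent, so $(x_1,\xi')\in\Sigma$ for some $\xi'$ with $|\xi-\xi'|\le C\epsilon$. By (W) and homogeneity, $\Lv_{(x_1,\xi')}(c)\le0$ for some unit vector $c$. Hence $\Lv_{(x_1,\xi)}(c)\le C\epsilon$.

Write $Z_c=X+iY$ and $f=Z_cv/v$. At $x_1$ we have
$$\bar Z_cv/v=2\bar Z_cR-\bar f=O(\epsilon),\qquad
\bar Z_cf=\bar Z_cZ_cv/v-f\bar Z_cv/v=O(\epsilon).$$
On the other hand,
$$\Re\bar Z_cf=(X^2+Y^2)R-[X,Y]\Theta=(X^2+Y^2)R+\tfrac12\Lv_{(x_1,\xi)}(c).$$
Thus $(X^2+Y^2)R\geq-C\epsilon$ at $x_1$. But $R+|x|^2$ has a maximum at $x_1$, so
$$(X^2+Y^2)R\le-(X^2+Y^2)|x|^2\le-c_0+C\epsilon$$
with a fixed $c_0>0$. This is a contradiction for small $\epsilon$. \qed

\section{Proof of Proposition \ref{p1}. The case of tubes}

On a tube we use the coordinates $x\in\R^n$, $y\in\R^{n+1}$, where $z_j=x_j+iy_j$ for $j\geq1$ and $z_0=F(x)+iy_0$. Let $\eta$ be dual to $y$. Then
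$$Z_j=\partial_{x_j}+i\partial_{y_j}+iF_{x_j}\partial_{y_0},\qquad\Lv=-2\eta_0F''.$$
After a Fourier transform in $y$, $Z_j$ becomes $e^{-\Phi}\partial_{x_j}e^\Phi$, where $\Phi=-\eta_0F-\sum_{j\geq1}\eta_jx_j$.

Let $\rho_0\in\Sigma$. Changing the sign of $z_0$ if necessary, we may assume that $\tau=-\eta_0>0$ at $\rho_0$. Then (W) says that $F''$ is nowhere positive definite on a small closed ball $\mathcal B$. Let $\mathcal B'$ be the concentric ball of half the radius. By Plancherel's theorem it suffices to prove, for $\tau$ large and $|\eta|\lesssim\tau$, that
\begin{equation}\label{poinc}
\|e^{-\Phi}f\|\lesssim\tau^{(n-1)/4}\|e^{-\Phi}\nabla f\|,\qquad f\in C_0^\infty(\mathcal B').
\end{equation}

Fix $x\in\mathcal B'$. The component of $x$ in $\mathcal B\cap\{\Phi\le\Phi(x)\}$ meets $\partial\mathcal B$. Otherwise $\Phi>\Phi(x)$ on the boundary of some open set containing $x$ and compactly contained in the interior of $\mathcal B$. For small $\epsilon>0$ the function $\Phi-\epsilon|\cdot|^2$ would then have an interior minimum, at which $F''>0$.

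These sublevel sets form a bounded subanalytic family, with parameters $x$ and $\eta/\tau$. In such a family, two points of one component of a fiber can be joined in the fiber by a curve of uniformly bounded length \cite{Te,Ha}. So $x$ is joined to $\partial\mathcal B$ by a curve $\gamma$ of bounded length on which $\Phi\le\Phi(x)$.

We thicken this curve. Put $\sigma=\tau^{-1/2}$ and $\nu=(\tau+|\nabla\Phi|^2)^{-1/2}\nabla\Phi$. Since $|\Phi''|\lesssim\tau$, the map $\sigma\nu$ is uniformly Lipschitz. For $x'\in\gamma$, $|e|\le\frac12$, $0\le t\le1$ and $p=\sigma|\nabla\Phi(x')|$, Taylor's formula gives
\begin{equation}\label{thick}
\Phi\big(x'+t\sigma(e-\nu(x'))\big)\le\Phi(x')+t\Big(\frac p2-\frac{p^2}{\sqrt{1+p^2}}\Big)+C\le\Phi(x)+C'.
\end{equation}
The curve $\gamma-\sigma\nu(\gamma)$ has bounded length. Take a shortest chain of balls $Q_0,\dots,Q_N$ of radius $\sigma/2$, centered on this curve and running from its first point to its last, with consecutive centers at most $\sigma/2$ apart. Then $N\lesssim1/\sigma$, the balls have bounded overlap, and $f=0$ on $Q_N$. By \eqref{thick}, $\Phi\le\Phi(x)+C'$ on all the $Q_i$ and on the convex hull $K$ of $x$ and $Q_0$.

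Let $f_i$ be the mean of $f$ over $Q_i$. Poincar\'e's inequality gives $|f_i-f_{i+1}|\lesssim\sigma^{1-n/2}\|\nabla f\|_{L^2(Q_i\cup Q_{i+1})}$. Summing and using the Schwarz inequality,
$$e^{-\Phi(x)}|f_0|\lesssim\sigma^{(1-n)/2}\|e^{-\Phi}\nabla f\|.$$
Integration along the segments in $K$ issuing from $x$ gives
$$e^{-\Phi(x)}|f(x)-f_0|\lesssim\int_{|x-x'|\le2\sigma}|x-x'|^{1-n}e^{-\Phi(x')}|\nabla f(x')|\,dx'.$$
Add these two inequalities and take the $L^2$ norm in $x$. Young's inequality gives \eqref{poinc}. \qed

\section{Proof of Proposition \ref{p2}}

An ordinary cut-off has a commutator with $Z$ of size at least $1$, which $(E_\kappa)$ cannot absorb. We correct the cut-off so that the commutator vanishes to high order where $n$ given multipliers vanish.

\subsection{The corrected cut-offs}

Let $g_1,\dots,g_n$ be smooth near $\rho_0$, and put $J=\det(H_jg_i)$. Consider formal series $\sum_{l\geq0}h^lT_l$, where the $T_l$ are differential operators in $(x,\xi)$ with coefficients in the ring $C^\infty[1/J]$. Let $\D^\nu$ be the set of series for which the coefficients of $T_l$ lie in the ideal $(g_1,\dots,g_n)^{\nu-2l}$ whenever $\nu>2l$.

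The symbol of $[Z_j,\Op(b)]$ has the expansion $\partial_jb$, where
$$\partial_j=H_j+\sum_{l\geq1}h^lE_{jl}$$
and $E_{jl}$ is a differential operator of order $l+1$. Composition with $\partial_j-H_j$ therefore preserves each $\D^\nu$. The $\partial_j$ commute, because the $Z_j$ do.

\begin{lemma}\label{formal}
For each $\nu$ there is $T\in\mathrm{Id}+\D^1$, polynomial in $h$, with $\partial_jT\in\D^\nu$ for all $j$.
\end{lemma}

\begin{proof}
For $\nu=0$ take $T=\mathrm{Id}$. Suppose that $R_j=\partial_jT\in\D^\nu$. Since $\partial_iR_j=\partial_jR_i$, we have $H_iR_j-H_jR_i\in\D^\nu$.

Choose $m_{ij}\in C^\infty[1/J]$ so that the fields $V_i=\sum_jm_{ij}H_j$ satisfy $V_ig_j=\delta_{ij}$. Write $R_i'=\sum_jm_{ij}R_j=\sum_lh^lR_{il}$. Then $V_iR_j'-V_jR_i'\in\D^\nu$ as well. Set
$$Y=\sum_{2l\le\nu}\frac{h^l}{\nu-2l+1}\sum_ig_iR_{il}\ \in\ \D^{\nu+1}.$$
Let $q=\nu-2l$. Modulo operators with coefficients in $(g_1,\dots,g_n)^{q+1}$, Euler's identity gives
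$$V_j\sum_ig_iR_{il}=R_{jl}+\sum_ig_iV_jR_{il}\equiv R_{jl}+\sum_ig_iV_iR_{jl}\equiv(q+1)R_{jl}.$$
So $V_jY\equiv R_j'$, and hence $\partial_jY\equiv H_jY\equiv R_j$, modulo $\D^{\nu+1}$. Replace $T$ by $T-Y$.
\end{proof}

\subsection{Jacobians of multipliers}

Again let $P_hu$ be negligible near $\rho_0$.

\begin{lemma}\label{jac}
Assume $(E_\kappa)$. If $g_1,\dots,g_n$ are smooth multipliers, then $J$ is a multiplier.
\end{lemma}

\begin{proof}
Choose $0<\epsilon\le\frac15$ so that $u$ is negligible where $|g|\geq h^\epsilon$, near $\rho_0$. Choose $\nu$ with $\nu\epsilon\geq\kappa+\epsilon$, and take $T$ from Lemma \ref{formal}. Let $0<\delta\le\epsilon$ be determined below. Suppose that $|J(\rho_h)|\geq h^{\delta/2}$. For a cut-off $\psi$ at $(\rho_h,\delta)$, put $\Psi=\Op(T\psi)$.

On $\supp\psi$ we have $|J|\gtrsim h^{\delta/2}$. The operator $T$ has finite order and involves a finite power of $1/J$. So there is $C_0$, independent of $\delta$, such that the symbols of $\Psi-\psi$ and of $[Z_j,\Psi]$ are, up to $O(h^\infty)$, finite sums of terms
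$$h^lg^\beta b,\qquad b\in h^{-C_0\delta}S_\delta,\quad\supp b\subset\supp\psi.$$
Here $|\beta|+2l\geq1$ for $\Psi-\psi$, and $|\beta|+2l\geq\nu$ for $[Z_j,\Psi]$. The remainder in the expansion of the commutator, stopped at order $h^\nu$, is such a term with $\beta=0$.

Split each term by means of $\theta(|g|^2/h^{2\epsilon})$, where $\theta\in C_0^\infty(\R)$ equals $1$ on $[0,4]$. The part containing $1-\theta$ is supported where $|g|\geq2h^\epsilon$, so it maps $u$ and $Z_ju$ to $O(h^\infty)$. The part containing $\theta$ lies in $h^{\epsilon(|\beta|+2l)-C_0\delta}S_\epsilon$.

Now fix $\delta$ with $C_0\delta\le\epsilon/2$. Then (b) and (c) of Lemma \ref{iter} hold with $\gamma=\epsilon/2$, and (a) follows from $(E_\kappa)$. So $u$ is negligible at $\rho_h$.
\end{proof}

\subsection{The ideal of multipliers}

\begin{lemma}\label{hyp}
Assume {\rm(K)} and $(E_\kappa)$ at $\rho_0$. If $P_hu$ is negligible near $\rho_0$, then so is $u$.
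\end{lemma}

\begin{proof}
In the Noetherian ring of real valued analytic germs at $\rho_0$, the multipliers form an ideal $I=(g_1,\dots,g_p)$. Let $W$ be the germ of $\Sigma_\geq\cap\{g_1=\dots=g_p=0\}$. It is the zero set of the subanalytic function $\mu+\sum|g_i|$, which is a multiplier by Lemma \ref{first}.

We use \L ojasiewicz's inequality \cite[Theorem 6.4]{BM}: if $f_1,f_2$ are continuous and subanalytic on a compact set, and $f_2$ vanishes on the zeros of $f_1$, then $|f_2|^N\le C|f_1|$ for some $N$. It shows that $I$ consists of all germs vanishing on $W$. In particular $I$ is a radical ideal.

Suppose that $1\notin I$. Let $\mathfrak p$ be a minimal prime of $I$, and choose $e\notin\mathfrak p$ with $e\mathfrak p\subset I$. Let $s$ be the rank modulo $\mathfrak p$ of the Jacobian matrix of $g_1,\dots,g_p$. We may assume that an $s\times s$ minor $J_0\notin\mathfrak p$ is formed from $g_1,\dots,g_s$. Let $\sigma_1,\dots,\sigma_n$ be the elementary symmetric functions of the eigenvalues of $\Lv$, so that $\Sigma_\geq=\Sigma\cap\{\sigma_1,\dots,\sigma_n\geq0\}$.

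Let $f$ be the product of $e$, $J_0$ and those $\sigma_i$ which are not in $\mathfrak p$. Then $f\notin I$, so there are points $\rho_1\in W$ arbitrarily near $\rho_0$ with $f(\rho_1)\neq0$. Only finitely many identities between germs are used below, and we take $\rho_1$ in a neighborhood where they all hold.

Near $\rho_1$, the set $Y=\{g_1=\dots=g_s=0\}$ is a connected manifold. By Cramer's rule, $TY$ is spanned by analytic fields $X$ for which each $Xg_i$ is zero or a minor of size $s+1$. Such minors lie in $\mathfrak p$. As $e(\rho_1)\neq0$, they are combinations of $g_1,\dots,g_p$ near $\rho_1$. By uniqueness for linear ordinary differential equations, all the $g_i$ vanish on $Y$.

It follows that the $\ell_j$ vanish on $Y$, and so do those $\sigma_i$ which lie in $\mathfrak p$. The other $\sigma_i$ are positive near $\rho_1$. Thus $Y\subset\Sigma_\geq$.

By Lemma \ref{jac}, the real and imaginary parts of all $n\times n$ minors of $(H_jg_i)$ belong to $I$, and so they vanish on $Y$. At each point of $Y$, therefore, some $H_c$ with $c\neq0$ annihilates all the $g_i$. This contradicts (K).
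\end{proof}

\subsection{The loss}

Choose a neighborhood $U$ of $\rho_0$ as in $(E_\kappa)$, so small that Lemma \ref{hyp} applies at each of its points. Take $b_0\prec b_1\prec b_2\prec b_3$ in $C_0^\infty(U)$, put $B_i=\Op(b_i)$, and define
\begin{equation}\label{Pt}
\tilde P=B_3^*P_hB_3+(1-B_2)^*(1-B_2).
\end{equation}
This is a bounded self-adjoint operator on $L^2$, equal to $P_h$ microlocally near $\supp b_1$. We have $w=B_2B_3w+(1-B_2)w+O(h^\infty)\|w\|$. Applying $(E_\kappa)$ to $B_3w$, we get $\tilde P\geq ch^{2\kappa}$.

Given $u$, set $w=\tilde P^{-1}B_1P_hu$. Then $P_h(u-w)$ is negligible near $\supp b_0$. By Lemma \ref{hyp}, so is $u-w$. Hence
$$\|B_0u\|\lesssim\|w\|+O(h^\infty)\lesssim h^{a-2\kappa}\|B_1Pu\|+O(h^\infty).$$
The Sobolev statement follows on squaring and integrating against $h^{-2(s+a-2\kappa)}\,dh/h$. \qed

\section{Proof of Proposition \ref{p3} (Optimality)}

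\begin{lemma}\label{hess}
For $x\neq0$ the Hessian $\phi''(x)$ has a negative eigenvalue.
\end{lemma}

\begin{proof}
Let $q(s,t)=\Re(s+it)^m$. It is homogeneous and harmonic, so by Euler's identity
$$\det(q^2)''=\frac{4(2m-1)}{m-1}\,q^2\det q''\le0.$$
Suppose that $\phi_0''(x)$ were positive definite. Then $(q^2)_{tt}(x_1,x_j)>0$ for each $j\geq2$. Put $\xi_1=1$, and choose $\xi_j$ to minimize the form $(q^2)''(x_1,x_j)$ on the vectors $(1,\xi_j)$. The minimum is $\det(q^2)''/(q^2)_{tt}\le0$. Summing over $j$ gives $\phi_0''(x)(\xi,\xi)\le0$, a contradiction. Finally, the Hessian of $|x|^{2k}$ is positive definite for $x\neq0$.
\end{proof}

Since the square root is increasing and concave, $F''$ also has a negative eigenvalue for small $x\neq0$. It has a positive one too. Indeed $\Delta\phi_0=2m^2\sum(x_1^2+x_j^2)^{m-1}$, and this dominates the other terms of $\Delta F$. Moreover $F''(0)=0$. So (W) holds, and $\Sigma_\geq$ lies over the totally real submanifold $\{x=0\}$, which gives (K). By Proposition \ref{p1}, $(E_\kappa)$ holds with $\kappa=\frac{n-1}4$.

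Let $\omega(y)$ be smooth, with small support and $\omega(0)=1$. Restricting an almost holomorphic extension of $\omega$ to $M$, we get a function $\tilde\omega$, with the same support in $y$, such that $\tilde\omega(0,y)=\omega(y)$ and $Z\tilde\omega=O(|x|^\infty)$. Let $\chi\in C_0^\infty(|x|<2)$ equal $1$ for $|x|\le1$. Put $R=h^{1/2k}$ and
$$v=\chi(x/R)\,\tilde\omega\,e^{-(z_0-1)/h}.$$
On $\supp v$ we have $|x|^{2k}\lesssim h$. Hence
$$e^{-\phi_0/h}\lesssim|e^{-(z_0-1)/h}|\lesssim e^{-\phi_0/3h}.$$
Integration over $|x|\le h^{1/2m}$ gives $\|v\|^2\gtrsim h^{n/2m}$.

The polynomial $q(1,t)$ has $m$ simple real roots, and $q(0,t)=\pm t^m$. So the zero set of $\phi_0$ is a finite union of lines, and on $1\le|x|\le2$ the function $\phi_0$ dominates the square of the distance to these lines. Since $Zz_0=0$,
\begin{align*}
\|Zv\|^2&\lesssim R^{-2}\int_{R\le|x|\le2R}e^{-2\phi_0/3h}dx+O(h^\infty)\\
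&\lesssim R^{n-2}\big(h/R^{2m}\big)^{(n-1)/2}\lesssim h^{\lambda_{m,k}}\|v\|^2.
\end{align*}
Each derivative of $e^{iy_0/h}v$ costs at most a factor $R/h$. So $v$ is negligible outside any neighborhood of the set of covectors $-dy_0$ at the points $(0,y)$, $y\in\supp\omega$. From now on we normalize $\|v\|=1$.

Take $b_0=1$ near that set, let $\tilde P$ be as in \eqref{Pt}, and put $w=\tilde P^{-1}v$. The Schwarz inequality gives $1\le(\tilde Pv,v)(w,v)$, so $(w,v)\gtrsim h^{-\lambda_{m,k}}$. Near $\supp db_0$ the family $P_hw$ is negligible, and by Lemma \ref{hyp} so is $w$. Therefore $w_h'=B_0w$ satisfies
$$Pw_h'=h^{-a}v+O(h^\infty),\qquad h^{-\lambda_{m,k}}\lesssim\|w_h'\|\lesssim h^{-(n-1)/2}.$$
Let $h_j=2^{-j}$, and sum over large $j$:
$$u=\sum_jj^{-1}h_j^{s+a}w'_{h_j}.$$
Up to $O(h_j^\infty)$ the terms have disjoint frequency supports. So $Pu\in H^s$, and $u\notin H^t$ for $t>s+a-\lambda_{m,k}$. Note also that $u\in H^{s+a-(n-1)/2}$. \qed

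\section{Proof of Theorem \ref{t1}}

If the Levi form is nowhere definite, then (W) holds everywhere. Propositions \ref{p1} and \ref{p2}, with $a=0$, give hypoellipticity and the stated bounds $2\kappa$ for the loss.

The converse is classical. If the Levi form is definite at a point of $\Sigma$, it is positive definite at some $(x_0,\xi_0)\in\Sigma$. Embed $M$ locally as a generic submanifold. The Levi polynomial then provides an analytic CR function $w$ with
\begin{equation}\label{peak}
w(x_0)=0,\qquad dw(x_0)=\xi_0,\qquad\Im w\geq c|x-x_0|^2.
\end{equation}
For $j\geq1$ the function $w^{j+1/2}$ is CR and of class $C^j$, but it is not smooth at $x_0$. \qed

\section{Proof of Theorem \ref{t2}}

We reduce to the boundary as in \cite{GS}. Because of the loss we cannot discard lower order terms, so we need an exact factorization of the boundary operator.

\subsection{The boundary operator}

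Normalize $|\db r|=1$ on $M$. The conjugate linear Hodge star identifies a $(0,n)$-form $u$ with a $(0,1)$-form $\alpha=\sum\alpha_jd\bar z_j$. Put $\dv\alpha=\sum\partial\alpha_j/\partial z_j$. Write the boundary value of $\alpha$ as $\beta=\beta'+g\,\db r$, with $\beta'$ orthogonal to $\db r$.

Up to a constant factor, the $\db$-Neumann problem becomes
\begin{equation}\label{bvp}
\Delta\alpha=f\ \text{ in }\Omega,\qquad\beta'=0\ \text{ and }\ \dv\alpha=0\ \text{ on }M.
\end{equation}
For $u\in\operatorname{Dom}\Box$ the traces exist as distributions, since $\alpha,\Delta\alpha\in L^2$, and they satisfy \eqref{bvp}. Conversely, forms in $H^2(\Omega)$ satisfying the boundary conditions belong to the domain.

Let $\Po$ be the Poisson operator and $G$ the Dirichlet Green operator of $\Delta$. Both are pseudolocal up to the boundary, and $\Po$ maps $H^t(M)$ to $H^{t+1/2}(\Omega)$. Consider the form
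$$Q(\alpha,\alpha)=\|\db\alpha\|^2+\|\dv\alpha\|^2.$$
Green's formula gives $Q(\Po\beta,\Po\tilde\beta)=(\mathcal R\beta,\tilde\beta)_M$, where $\mathcal R$ is a formally self-adjoint classical pseudodifferential operator of order $1$. In the splitting $(\beta',g)$, write
$$\mathcal R=\begin{pmatrix}A&\mathcal C^*\\ \mathcal C&\mathcal S\end{pmatrix}.$$
The boundary term coming from $\db\alpha$ is its contraction with $\db r$, which is tangential. So $\mathcal C\beta'+\mathcal Sg$ is a nonzero constant multiple of $\dv\Po\beta|_M$.

For a function $v$ on $M$, the form $\db\Po v$ is harmonic, and it is annihilated by $\db$ and by $\dv$. Its boundary value is $\db_bv+(\Lambda v)\db r$, where $\Lambda$ is a pseudodifferential operator of order $1$. This boundary value lies in the kernel of $\mathcal R$, so
$$A\db_b+\mathcal C^*\Lambda=0,\qquad\mathcal C\db_b+\mathcal S\Lambda=0.$$
Eliminating $\mathcal C$, we obtain
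\begin{equation}\label{factor}
\Lambda^*\mathcal S\Lambda=\db_b^*A\db_b .
\end{equation}

The principal symbols are computed in the tangent half space $\Im z_0>0$. Let $\xi=(\tau,\xi')$ be a boundary covector, with $\tau$ dual to $\Re z_0$. Then $\Sigma^-=\{\xi'=0,\ \tau<0\}$. The harmonic function $E=e^{ix\cdot\xi-|\xi|\Im z_0}$ satisfies
$$\partial_{\bar z_0}E=\tfrac i2(\tau-|\xi|)E,\qquad\partial_{z_0}E=\tfrac i2(\tau+|\xi|)E.$$
The symbol of $\mathcal R$ is the integral in $\Im z_0$ of $|\db(\beta E)|^2+|\dv(\beta E)|^2$. So, up to nonzero constants:
\begin{itemize}
\item $\mathcal S$ has symbol $(|\xi'|^2+(\tau+|\xi|)^2)/|\xi|$, and is elliptic off $\Sigma^-$;
\item $\Lambda$ has symbol $\tau-|\xi|$, and is elliptic on $\Sigma^-$;
\item on $\Sigma^-$ the symbol of $A$ is the positive definite form $|\tau||\beta'|^2$.
\end{itemize}
Near $\Sigma^-$, therefore, \eqref{factor} is a positive function times an operator \eqref{P} with $a=1$.

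\subsection{Sufficiency}

If the Levi form of $\Omega$ is nowhere negative definite on $V$, then (W) holds on $\Sigma^-$ over $V$. Let $\kappa$ be given by Proposition \ref{p1}; here $d=2n+1$.

Let $\alpha$ solve \eqref{bvp}, with $f\in H^s$ near a point of $V$ and $s\geq0$. Then $\alpha=Gf+\Po(g\,\db r)$, and $\mathcal Sg$ is a constant multiple of $\dv Gf|_M$. So $\mathcal Sg\in H^{s+1/2}$ near that point. Off $\Sigma^-$ we get $g\in H^{s+3/2}$.

On $\Sigma^-$, write $g=\Lambda v$ microlocally. By \eqref{factor}, $\db_b^*A\db_bv\in H^{s-1/2}$. Proposition \ref{p2} gives $v\in H^{s+1/2-2\kappa}$. Hence $g\in H^{s-1/2-2\kappa}$, and $\alpha\in H^{s-2\kappa}$ near the point. Smoothness follows in the same way.

\subsection{Necessity}

For a suitable constant $c_1$ and any $g$, the form
\begin{equation}\label{lift}
\alpha[g]=\Po(g\,\db r)+c_1r\,\Po\big((\mathcal Sg)\db r\big)
\end{equation}
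satisfies both boundary conditions and has boundary value $g\,\db r$. It lies in $H^2$ if $g,\mathcal Sg\in H^{3/2}$. Also $\Delta\alpha[g]\in H^s$ wherever $\mathcal Sg\in H^{s+1/2}$.

Suppose that the Levi form of $\Omega$ is negative definite at $x_0\in V$. Then $\Lv>0$ at the covectors $\rho_0\in\Sigma^-$ over $x_0$. Take $w$ as in \eqref{peak}, and let $v$ be $w^{j+1/2}$, with $j$ large, multiplied by a cut-off function equal to $1$ near $x_0$.

Over $x_0$ the set $WF(v)$ is nonempty and lies in $\Sigma$. It misses the opposite ray, where $\Lv<0$, by Propositions \ref{p1} and \ref{p2}. So $\rho_0\in WF(v)$, and $g=\Lambda v$ is singular at $x_0$. But $\mathcal Sg=-\mathcal C\db_bv$ is smooth near $x_0$. The form $\alpha[g]$ shows that $\Box$ is not hypoelliptic at $x_0$. \qed

\section{Proof of Theorem \ref{t3}}

Choose $m$ and $k$ with $\lambda_{m,k}>\lambda$. For $\zeta\in(\C\setminus0)^{n+1}$ put $x_j=\log|\zeta_j|$ and $x=(x_1,\dots,x_n)$. With $\phi$ as in \eqref{phi}, let
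$$\Omega=\{\rho<0\},\qquad\rho=x_0^2-\phi(x)-1.$$
Since $k>m$, the $x_j$ are bounded on $\Omega$. On $\rho=0$ we have
$$\Big(\frac{x_0}2\partial_{x_0}+\frac1{2m}x\cdot\nabla_x\Big)\rho=x_0^2-\phi_0+\frac km|x|^{2k}\geq1.$$
So $\Omega$ is connected and has real analytic boundary. This boundary is a tube in the coordinates $z_j=\log\zeta_j$.

If $x\neq0$, Lemma \ref{hess} shows that the real Hessian of $\rho$ is positive on a two dimensional plane. This plane meets the tangent hyperplane to $\{\rho=0\}\subset\R^{n+1}$ in a line at least, so the Levi form of $\Omega$ has a positive eigenvalue. On the two totally real tori $\{x=0,\ x_0=\pm1\}$ the Levi form vanishes. Thus (K) holds on $\Sigma^-$, and by Theorem \ref{t2}, $\Box$ is hypoelliptic on $(0,n)$-forms at every boundary point.

Near $z=(1,0,\dots,0)$ the boundary is the tube of Proposition \ref{p3}, and the covector $\rho_0$ of that proposition lies in $\Sigma^-$. Part (2) follows from Theorem \ref{t1} and Proposition \ref{p3}.

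For part (1), apply Proposition \ref{p3} to $\db_b^*A\db_b$, with $a=1$ and with $s-\frac12$ in place of $s$. We get $v$, with wave front set near $\rho_0$, such that
$$\db_b^*A\db_bv\in H^{s-1/2},\qquad v\in H^{s+1/2-(n-1)/2},\qquad v\notin H^{s+1/2-\lambda}.$$
Let $g=\Lambda v$. By \eqref{factor} and the ellipticity of $\Lambda$ near $\rho_0$, we have $\mathcal Sg\in H^{s+1/2}$ and $g\notin H^{s-1/2-\lambda}$. Since $s\geq\frac{n+3}2$, also $g\in H^{3/2}$. So the form $\alpha[g]$ of \eqref{lift} corresponds to an element of $\operatorname{Dom}\Box$, and $\Delta\alpha[g]\in H^s(\Omega)$. By the trace theorem, $\alpha[g]\notin H^{s-\lambda}(\Omega)$. \qed

\begin{remark}\label{product}
\rm Condition (K) cannot be omitted from Theorem \ref{t1}, even when all CR distributions are smooth. We use Christ's device \cite{Ch}. Let $V$ be as in Theorem \ref{t3}, and consider the hypersurface $V\times\C$. Its Levi form is nowhere definite. Its CR distributions are holomorphic families of CR distributions on open subsets of $V$, and so they are smooth.

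Its Kohn Laplacian is $\Box_b-\partial_\zeta\partial_{\bar\zeta}$, $\zeta\in\C$. Let $\Pi$ be the spectral projection of $\Box_b$ on $L^2(\partial\Omega)$ for the interval $[0,1]$. Then $\cosh(2\Re\zeta\sqrt{\Box_b})\,\Pi f$ is a null solution for every $f\in L^2$. If the operator were hypoelliptic, the closed graph theorem would make $\chi\Pi$ compact for each $\chi\in C_0^\infty(V)$. But the unit vectors $v$ of Section 6 are supported in a fixed compact subset of $V$, tend weakly to $0$, and satisfy $\|(1-\Pi)v\|\le\|\db_bv\|\to0$. This is a contradiction.
\end{remark}

\end{document}
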